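\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cT{\mathcal{T}}
\def\fN{\mathfrak{N}}
\def\Ga{\Gamma}
\def\De{\Delta}
\def\La{\Lambda}
\def\ep{\varepsilon}
\def\vr{\varrho}
\def\id{\operatorname{id}}
\def\supp{\operatorname{supp}}
\def\diam{\operatorname{diam}}

\title{Groups of critical ultradifferentiable regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every log-convex, strongly non-quasianalytic weight sequence $M$ we construct a finitely
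generated simple group of circle diffeomorphisms whose optimal regularity, over all closed manifolds
of all dimensions, is the Denjoy--Carleman class $\cE^{\{M\}}$: the group has a nontrivial action
in an ultradifferentiable class $\cF$ if and only if $\cE^{\{M\}}\subseteq\cF$.
In particular, every $s>1$ is the critical Gevrey order of a finitely generated group, and no
ultradifferentiable class accommodates all finitely generated groups of smooth circle diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the algebraic structure of a finitely generated group can
single out a regularity class between $C^\infty$ and $C^\omega$, and that it can do so independently
of the manifold on which the group acts.

Below $C^\infty$ this is the problem of \emph{critical regularity}. Kim and Koberda \cite{KK20}
constructed, for each real $\alpha\ge1$, finitely generated groups of $C^\alpha$-diffeomorphisms of the
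circle which have no faithful $C^\beta$-action on the circle for $\beta>\alpha$. Mann and Wolff \cite{MW}
derived such examples from a rigidity theorem. The question of higher dimensions was raised in
\cite{MW} and \cite{KKbook}, and Escayola and Nyberg-Brodda \cite{ENB} recently obtained groups of
prescribed critical regularity on each sphere $S^n$. These theorems concern finite differentiability and
a fixed manifold. At the other end of the scale, Thompson's group $T$ acts smoothly on the circle
\cite{GS}, but not analytically. We are not aware of an earlier result which distinguishes two Gevrey
classes by their finitely generated groups of diffeomorphisms, even on the circle.

The gap between $C^\omega$ and $C^\infty$ is filled by the ultradifferentiable classes. A smooth function
belongs to the Denjoy--Carleman class $\cE^{\{M\}}$ if locally $|f^{(k)}|\le C\rho^k k!\,M_k$; the
sequence $M_k=k!^{s-1}$ gives the Gevrey class of order $s$. More general classes, of Roumieu or of
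Beurling type, are defined by weight functions and by weight matrices \cite{RS}.

With each log-convex, strongly non-quasianalytic sequence $M$ we associate a finitely generated simple
group $\Ga_M$ of $\cE^{\{M\}}$-diffeomorphisms of the circle. We prove that, for every
ultradifferentiable class $\cF$,
\begin{equation}\label{eq:main}
\begin{gathered}
\Ga_M\text{ has a nontrivial action of class $\cF$}\\
\text{on some closed manifold}
\end{gathered}
\quad\Longleftrightarrow\quad \cE^{\{M\}}\subseteq\cF,
\end{equation}
see Theorem~\ref{thm:main}. There is no restriction on the dimension. In fact, a single element of
$\Ga_M$ is responsible: in every nontrivial smooth action, and in every atlas, its derivatives of large
order $k$ are somewhere as large as $c^kk!\,M_k$, see Theorem~\ref{thm:lower}.

It follows that each $s>1$ occurs as the critical Gevrey order of a finitely generated simple group,
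both as an attained and as an unattained infimum, see Corollary~\ref{cor:Gevrey}. Moreover, however
large the class $\cF$ is, some finitely generated group of smooth circle diffeomorphisms has no
nontrivial action of class $\cF$ on any closed manifold, see Corollary~\ref{cor:smooth}.
Compactness is essential, since every countable group acts by deck transformations on a real analytic
surface. While $\cF$ is arbitrary in \eqref{eq:main}, our construction does need the hypothesis on $M$;
we do not decide whether quasianalytic classes can be critical in this sense.

Let us indicate the proof. A function of class $\cE^{\{M\}}$ is bounded by $C\inf_kM_k(Cr)^k$ at
distance $r$ from a flat point, and $\Ga_M$ contains an element which saturates this bound on the
circle. To transfer this to an unknown action on a manifold $X$ we need flat points in $X$, and we need
to know that the translation by $r$ moves them by a distance comparable to $r$. A H\"older estimate
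would not do, since it changes the Gevrey order. The flat points come from an entropy argument.
The Lipschitz estimate is forced by two auxiliary generators. One of them makes the translation by
$2^{-j}$ locally a word of length $O(\log j)$, through Waring's problem. The other makes it close
to the identity in $X$, through the pigeonhole principle.

Several ideas are borrowed. Storing a sequence of small diffeomorphisms in finitely many generators goes
back to Calegari and Freedman \cite{CF} and Avila \cite{Avila}; Hurtado \cite{Hurtado} used it to control
abstract homomorphisms. Playing the growth of a group against the growth of derivatives is in the
spirit of \cite{HKR}. Proposition~\ref{prop:inv} is a variant of the inequality between entropy,
dimension, and exponents, cf.\ \cite{Ledrappier}. From Rainer and Schindl \cite{RS} we use stability
under composition and the description of weight function classes by weight matrices.

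Section~\ref{sec:weights} provides the required cutoff functions, and Section~\ref{sec:group} contains
the construction of the group. Flat points are found in Section~\ref{sec:flat}, the Lipschitz estimate
is proved in Section~\ref{sec:trans}, and the main results are deduced in Section~\ref{sec:crit}.

\subsection*{Notation and conventions}
We identify $S^1=\R\cup\{\infty\}$. An \emph{arc} is a connected proper subset of $S^1$ with nonempty
interior, and \emph{dyadic} means belonging to $\Z[\frac12]$. We write $[g,k]=gkg^{-1}k^{-1}$, and $H'$
for the commutator subgroup of $H$.

Manifolds are smooth, closed, and of positive dimension, but not necessarily connected. We embed them in
a Euclidean space and use the distance $|x-y|$ and the induced Riemannian metric. A diffeomorphism is
\emph{flat} at $x$ if it has the same infinite jet at $x$ as the identity.
The constants $C,c>0$ may change from line to line.

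\section{Weight sequences and ultradifferentiable diffeomorphisms}\label{sec:weights}

\subsection{Ultradifferentiable classes}\label{ssec:classes}
Let $\fN=\{N^\lambda\}$ be a family of positive sequences, indexed by a subset of $\R$ and increasing in
$\lambda$. A smooth mapping $f$ on an open subset of $\R^n$ belongs to $\cE^{\{\fN\}}$,
respectively $\cE^{(\fN)}$, if for each compact subset $K$
\[
\sup_{x\in K,\ k\in\N}\frac{\|f^{(k)}(x)\|}{\rho^k\,k!\,N^\lambda_k}<\infty
\]
for some, respectively all, $\lambda$ and $\rho>0$. By an \emph{ultradifferentiable class} $\cF$ we mean
any of these. A single sequence $N$ gives the Denjoy--Carleman classes $\cE^{\{N\}}$ and $\cE^{(N)}$.
The classes $\cE^{\{\omega\}}$ and $\cE^{(\omega)}$ defined by a weight function are of this form as
well, by \cite[Thm.~5.14]{RS}.

A smooth action on a manifold is \emph{of class $\cF$} if, in some smooth atlas, the local expressions
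of all group elements belong to $\cF$.

\subsection{Weight sequences}\label{ssec:M}
Let $M=(M_k)$ be a positive sequence with $M_0=1$, and set $m_k:=M_k/M_{k-1}$. We assume throughout
that $M$ is \emph{log-convex}, i.e., $(m_k)$ is nondecreasing, and \emph{strongly non-quasianalytic}, i.e.,
\begin{equation}\label{eq:snq}
\exists A\ge1\ \forall k\ge1:\quad \sum_{j\ge k}\frac1{jm_j}\le\frac A{m_k}.
\end{equation}
Then $m_k\to\infty$. The function $h_M(r):=\inf_kM_kr^k$ is nondecreasing, and
\begin{equation}\label{eq:hM}
h_M(r)=M_pr^p\quad\text{if }m_p\le 1/r\le m_{p+1}.
\end{equation}
By log-convexity, $\cE^{\{M\}}$ contains $C^\omega$, is stable under composition
\cite[Lemma~2.2, Prop.~3.1]{RS}, and satisfies the inverse mapping theorem \cite{Komatsu}.
So the $\cE^{\{M\}}$-diffeomorphisms of $S^1$ form a group.

The next lemma rests on optimal cutoff functions, cf.\ \cite{Bruna}.

\begin{lemma}\label{lem:glue}
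There are $c_0,r_0>0$ and an integer $\nu\ge1$ such that $\eta(r):=c_0h_M(c_0r)$, $0<r\le r_0$,
has the following properties.
\begin{enumerate}[$(1)$]
\item $2^{-r^{-\nu}}\le\eta(r)\le r/16$.
\item There is an even function $\chi_r\in\cE^{\{M\}}(\R)$ with values in $[0,1]$ which equals $1$
on $[-r,r]$ and is supported in $[-2r,2r]$.
\item Let $I_\alpha=[p_\alpha-2r_\alpha,p_\alpha+2r_\alpha]$, $r_\alpha\le r_0$, be pairwise disjoint
intervals in $[-10,10]$. Let $A_\alpha$ be affine functions with
$|A_\alpha|,|A_\alpha'|\le\eta(r_\alpha)$ on $I_\alpha$. Then there is an
$\cE^{\{M\}}$-diffeomorphism of $\R$ which equals $\id+A_\alpha$ on
$[p_\alpha-r_\alpha,p_\alpha+r_\alpha]$, for all $\alpha$, and equals $\id$ outside $\bigcup I_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(2) For small $r$ put $s:=r/(1+A)$ and choose $p\ge1$ with $m_p\le1/s<m_{p+1}$. Set $a_j:=s/p$ for
$1\le j\le p$ and $a_j:=1/(jm_j)$ for $j>p$. Then $\sum a_j\le r$, by \eqref{eq:snq}. Let $\chi_r$ be the
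convolution of the indicator function of $[-\frac32r,\frac32r]$ with the uniform probability densities on
all the intervals $[-\frac12a_j,\frac12a_j]$. Then $|\chi_r^{(k)}|\le2^k/(a_1\cdots a_k)$, see
\cite[Thm.~1.3.5]{Hormander}. We claim that
\begin{equation}\label{eq:chi}
h_M(s/e)\,|\chi_r^{(k)}|\le2^kk!\,M_k,\quad k\in\N.
\end{equation}
Indeed, $h_M(s/e)\le e^{-p}M_ps^p$. For $k\le p$ use $M_ps^p\le M_ks^k$ and $p^k\le e^pk!$. For $k>p$ use
the case $k=p$ and $(a_{p+1}\cdots a_k)^{-1}=k!M_k/(p!M_p)$.

(3) If $c_0\le1/(e(1+A))$, then \eqref{eq:chi} bounds the $k$th derivative of each partial sum of
$\sum_\alpha A_\alpha\,\chi_{r_\alpha}(\cdot-p_\alpha)$ by $c_0(1+1/m_1)2^kk!M_k$. By the Arzel\`a--Ascoli
theorem the sum is smooth and satisfies the same bounds. For small $c_0$ its derivative is at most
$\frac12$ in modulus, and we add $\id$.

(1) The upper bound holds for small $c_0$, since $h_M(r)\le M_1r$. Let $\Sigma_k$ denote the sum in
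\eqref{eq:snq}. Then $\Sigma_k-\Sigma_{k+1}\ge\Sigma_k/(Ak)$, so $\Sigma_k=O(k^{-1/A})$. As
$\Sigma_k\ge1/(2m_{2k})$, we get $m_k\ge ck^{1/A}$. With $k!\ge x^ke^{-x}$ for $x=(cr)^{-A}$ this gives
$M_kr^k\ge(cr)^kk!^{1/A}\ge e^{-x/A}$. So any $\nu>A$ will do, if $r_0$ is small.
\end{proof}

\section{The group \texorpdfstring{$\Ga_M$}{Gamma}}\label{sec:group}

\subsection{Generators}\label{ssec:gen}
Consider the M\"obius transformations
\[
t_\tau(x):=x+\tau,\qquad \De(x):=2x,\qquad \theta(x):=-1/x.
\]
We define four $\cE^{\{M\}}$-diffeomorphisms $\phi_1,\dots,\phi_4$ supported in $[-10,10]$. With
$\chi(x):=\chi_{r_0}(r_0x)$ let
\[
\phi_1(x):=x+\int_0^x\big(\chi(y)-\tfrac12\chi(y-5)-\tfrac12\chi(y+5)\big)\,dy,
\]
so that $\phi_1=\De$ on $[-1,1]$. The other three are given by Lemma~\ref{lem:glue}(3); we list the
centers $p_\alpha$, the radii $r_\alpha$, and the functions $A_\alpha$. Let $\kappa:=2\nu+1$, and let
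$i_0$ be a large integer.

\smallskip\noindent$(\phi_2)$
For $i\ge i_0$ take the radius $r_i:=(4i)^{-2}$, a dyadic center $p_i$ with $|p_i-1/i|\le r_i$, and the
function $\sigma_i(x-p_i)$, where $\sigma_i:=2^{-i^\kappa}$.

\smallskip\noindent$(\phi_3)$
For $l\ge i_0$ let $d_l$ be the power of $2$ in $(\frac{r_l}{4l},\frac{r_l}{2l}]$, let
$s_l:=2^{-l-3}d_l$, and consider the points
\[
p_{l,\beta,w}:=p_l+\beta d_l+8ws_l\in[p_l,p_l+\tfrac12r_l],\qquad 0\le\beta<l,\quad 0\le w<2^l,
\]
where $\beta$ and $w$ are integers. Write $w=\sum_\beta w_\beta2^\beta$ with $w_\beta\in\{0,1\}$.
Take as centers those $p_{l,\beta,w}$ for which $w_\beta=1$, each with the radius $s_l$ and the
constant function $\tau_l:=2^{-8^{\nu l}}$.

\smallskip\noindent$(\phi_4)$
For $k\ge i_0$ take the radius $\vr_k:=32^{-k}$, the center $\frac52\vr_k$, and the constant function
$\ep_k$, where $\ep_k$ is the power of $2$ in $(\frac12\eta(\vr_k),\eta(\vr_k)]$.

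\smallskip
In each case the intervals are disjoint. We choose $i_0$ so large that all radii are at most $r_0$ and,
for $l\ge i_0$,
\[
\sigma_l\le\eta(r_l),\qquad s_l\ge4^{-l},\qquad \tau_l\le\eta(s_l),\qquad \sigma_l,\tau_l\le s_l/100;
\]
this is possible by Lemma~\ref{lem:glue}(1).

The involution $\theta_*:=t_{100}\theta t_{-100}$ maps $[-10,10]$ into $(100,101)$. So
$f_i:=[\phi_i,\theta_*]$ has compact support in $\R$, equals $\phi_i$ on $[-10,10]$, and satisfies
$\theta_*f_i\theta_*=f_i^{-1}$. We set
\[
B:=\langle t_1,\De,f_1,f_2,f_3,f_4\rangle,\qquad G:=\langle B,\theta\rangle,\qquad \Ga=\Ga_M:=G'.
\]
The group $B$ fixes $\infty$ and contains all maps $x\mapsto2^kx+\tau$ with $k\in\Z$ and $\tau$ dyadic.
The dyadic translations $t_\tau=[\De,t_\tau]$ belong to $\Ga$.

For an open arc $I$ let $G_I$ be the group of elements of $G$ with compact support in $I$. For
$q\in S^1$ put
\[
D_q:=(G_{S^1\setminus\{q\}})'.
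\]
The following lemma is proved by the classical method of Higman \cite{Higman} and Epstein \cite{Epstein}.

\begin{lemma}\label{lem:simple}
Let $I$ be an open arc.
\begin{enumerate}[$(1)$]
\item For each closed arc $J\subseteq I$ and each open arc $U\subseteq I$ there is $g\in G_I'$ with
$gJ\subseteq U$.
\item A subgroup $H$ of $G$ which is normalized by $G_I'$ and moves a point of $I$ contains $G_I'$.
In particular, $G_I'$ is simple, and it is non-abelian.
\item $\Ga$ is simple, has finite index in $G$, and contains $\theta$. It is generated by
$D_q\cup D_{q'}$ whenever $q\ne q'$.
\end{enumerate}
\end{lemma}

In particular, $\Ga$ is finitely generated and acts minimally on $S^1$.

\begin{proof}
(1) Conjugating $f_1$ by affine maps in $B$ and by $\theta$, we see that each point is moved by elements
supported in arbitrarily small neighborhoods of it. So, for any open arc $V$, the group $G_V$ has no
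fixed point in $V$, and its orbits in $V$ accumulate at both ends. Write $I=(x_0,x_1)$ and $U=(y_0,y_1)$.
First move $J$ into $(y_0,x_1)$ by $G_I$, and then into $U$ by $G_{(y_0,x_1)}$. This gives $g\in G_I$.
Let $J_1\subseteq I$ be a closed arc containing $J$ and $\supp g$, and choose $c\in G_I$ with
$cJ_1\cap J_1=\emptyset$. Then $[g,c]\in G_I'$ agrees with $g$ on $J$.

(2) Let $a,b\in G_I$ be supported in a closed arc $J\subseteq I$, and choose $c,c'\in G_I$ such that
$J,cJ,c'J$ are disjoint. Then $[a,b]=[[a,c],[b,c']]$. So $G_I'$ is perfect, for every $I$, and it is
nontrivial by (1). Now choose $k\in H$ and an open arc $U\subseteq I$ with $kU\cap U=\emptyset$. For
$a,b\in G_U'$ we have $[a,b]=[[a,k],b]\in H$. Thus $G_U'\subseteq H$, and (1) gives $G_I'\subseteq H$.

(3) Let $H:=\langle D_q,D_{q'}\rangle\subseteq\Ga$. Any $a,b\in G_{S^1\setminus\{y\}}$ are trivial on a
common open arc $U\not\ni q$. By (1) there is $g\in D_q$ with $gq'\in U$, and then
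$g^{-1}[a,b]g\in D_{q'}$. So $H$ is generated by all the $D_y$. Hence it is normal in $G$, and it is
simple by (2).

The elements which are trivial on some open arc generate a normal subgroup of $G$. It contains the
$f_i$ and $\De=f_1(f_1^{-1}\De)$. Because of the relations
\begin{equation}\label{eq:rel}
t_1=[\De,t_1],\qquad \theta^2=(\theta t_1)^3=1,
\end{equation}
it is all of $G$. By (1), any two such elements have $H$-conjugates with disjoint supports. Therefore
$G/H$ is abelian and $H=\Ga$. By \eqref{eq:rel}, $t_1,\theta\in\Ga$. The remaining generators are
conjugate to their inverses, so $G/\Ga$ is finite.
\end{proof}

\subsection{Local equivalence}
For $g,g'\in G$ and $q\in S^1$ we define
\[
g\equiv_qg'\quad:\Leftrightarrow\quad g^{-1}g'\in D_q.
\]
Since $gD_qg^{-1}=D_{gq}$, this relation obeys the same rules as equality of germs: if $g\equiv_qg'$ and
$k\equiv_{gq}k'$, then $kg\equiv_qk'g'$ and $g^{-1}\equiv_{gq}g'^{-1}$. It may be finer than equality of
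germs, but commutators do not see the difference.

\begin{lemma}\label{lem:comm}
Let $U\subseteq\R$ be an open interval, and let $g,g',k,k'\in B$ satisfy $g=g'$ and $k=k'$ on $U$. If the
points $q$, $k^{-1}q$, $g^{-1}k^{-1}q$, $kg^{-1}k^{-1}q$ lie in $U$, then $[g,k]\equiv_q[g',k']$.
\end{lemma}

\begin{proof}
The elements of $B$ which agree on each compact interval with some element of $G_\R$ form a normal
subgroup of $B$. It contains the $f_i$, and it contains $\De$, because $\De^jf_1\De^{-j}=\De$ on
$[-2^j,2^j]$. By \eqref{eq:rel} it equals $B$.

We show that, for any $k\in B$ and any $g,g'$ which agree on $U$,
\begin{equation}\label{eq:conj}
gkg^{-1}\equiv_{gy}g'kg'^{-1}\quad\text{if }y,ky\in U.
\end{equation}
Take $\tilde k\in G_\R$ which equals $k$ near $y$, and an interval $[y_0,y_1]\subseteq U$ with $y$ and $ky$
in its interior. By Lemma~\ref{lem:simple}(1), some element of $G_{(-\infty,y_0)}G_{(y_1,\infty)}$ maps
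$\supp\tilde k$ into $U$. Conjugating $\tilde k$ by it, we obtain $k=k_1k_2$ with $k_1\in G_U$ and $k_2$
trivial near $y$. The element $c:=g^{-1}g'$ is trivial on $U$ and commutes with $k_1$. Thus
$k^{-1}ckc^{-1}=[k_2^{-1},c]\in D_y$, which is \eqref{eq:conj}.

Now \eqref{eq:conj} with $y=g^{-1}k^{-1}q$ gives $[g,k]\equiv_q[g',k]$. Applied to $(k,k',g'^{-1})$ in
place of $(g,g',k)$, with $y=k^{-1}q$, it gives $[g',k]\equiv_q[g',k']$.
\end{proof}

We can now record what $f_2$, $f_3$, and $f_4$ are designed for. Put
\[
T_j:=t_{2^{-j}},\qquad j_l:=8^{\nu l}+l^\kappa,\qquad u:=[f_2,f_3],\qquad g_*:=[\De,f_4].
\]

\begin{lemma}\label{lem:rel}
For $i,l,k\ge i_0$ we have:
\begin{enumerate}[$(1)$]
\item If $0<\tau\le r_i/100$ is dyadic and $|q-p_i|\le\frac34r_i$, then
$[f_2,t_\tau]\equiv_qt_{\sigma_i\tau}$.
\item Let $|q-p_{l,\beta,w}|\le\frac12s_l$. Then $u\equiv_qT_{j_l}$ if $w_\beta=1$, and $u\equiv_q1$ if
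$w_\beta=0$.
\item For $q_k:=\frac{13}4\vr_k$ we have $g_*\equiv_{q_k}t_{\ep_k}$ and $g_*\equiv_{q_k+8\vr_k}1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $[p_i-r_i,p_i+r_i]$ the map $f_2$ is affine with dyadic coefficients and slope $1+\sigma_i$. Let
$y:=q-\tau$ and $\tau':=(1+\sigma_i)\tau$. Choose a dyadic $p$ such that $p':=f_2(p)$ satisfies
$|p'-y|\le\tau$, and write $\De_p:=t_p\De t_{-p}$. On $U=(y-5\tau,y+5\tau)$ we have
$f_2\De_pf_2^{-1}=\De_{p'}$ and $f_2t_\tau f_2^{-1}=t_{\tau'}$. Since $t_\tau=[\De_p,t_\tau]$,
Lemma~\ref{lem:comm} yields
\[
f_2t_\tau f_2^{-1}=[f_2\De_pf_2^{-1},f_2t_\tau f_2^{-1}]\equiv_y[\De_{p'},t_{\tau'}]=t_{\tau'}.
\]
Multiply on the right by $t_{-\tau}$.

(2) Let $U$ be the open $s_l$-neighborhood of $p_{l,\beta,w}$. There $f_2^{\pm1}$ and $f_3^{\pm1}$ move
points by at most $s_l/100$. If $w_\beta=0$, then $f_3=\id$ on $U$, so $u\equiv_q[f_2,1]=1$. If $w_\beta=1$,
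then $u\equiv_q[f_2,t_{\tau_l}]\equiv_qt_{\sigma_l\tau_l}=T_{j_l}$, by (1).

(3) We have $f_4=t_{\ep_k}$ on $(\frac32\vr_k,\frac72\vr_k)$, where $\ep_k\le\vr_k/16$, and $f_4=\id$ on
$(\frac92\vr_k,16\vr_k)$. Apply Lemma~\ref{lem:comm} to these two intervals.
\end{proof}

\section{Invariant measures and flat points}\label{sec:flat}

\begin{proposition}\label{prop:inv}
If $G$ acts smoothly on a manifold $Y$, then $G_\R$ preserves a probability measure on $Y$.
\end{proposition}

\begin{proof}
By compactness it suffices to treat the subgroup $H$ generated by a finite symmetric set
$S\subseteq G_\R$ with $1\in S$. Suppose that $H$ has no invariant probability measure. Let
$W(\mu,\mu')$ be the supremum of $\int\psi\,d(\mu-\mu')$ over all $1$-Lipschitz functions $\psi$. Again by
compactness, there is $\delta>0$ such that
\begin{equation}\label{eq:gap}
\max_{\gamma\in S}W(\gamma\mu,\mu)\ge3\delta\quad\text{for all probability measures }\mu.
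\end{equation}
Let $\La\ge2$ be a Lipschitz constant for the elements of $S$.

Fix an integer $P\ge1$. There are translations $c_1,\dots,c_P\in G$ such that the groups $c_iHc_i^{-1}$
commute pairwise. The operators $\mu\mapsto|S|^{-1}\sum_{\gamma\in S}c_i\gamma c_i^{-1}\mu$ commute, and
so have a common fixed probability measure $\mu$. Let $y$ be a random point with law $\mu$, and let
$\gamma_{i,l}$, $1\le i\le P$, $1\le l\le L$, be uniformly distributed in $S$, all independent. Put
\[
w_i:=c_i\gamma_{i,1}\cdots\gamma_{i,L}c_i^{-1},\qquad x:=w_1\cdots w_Py.
\]
Partition $Y$ into at most $C_P\La^{L\dim Y}$ Borel sets whose images under each $c_i^{-1}$ have diameter
at most $\delta\La^{-L}$. Let $\xi$ be the set containing $x$. By independence and the chain rule for the
mutual information $\mathbf I$,
\begin{equation}\label{eq:info}
\log C_P+L\dim Y\log\La\ \ge\ \mathbf I\big(\xi;(\gamma_{i,l})_{i,l}\big)
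\ \ge\ \sum_{i,l}\mathbf I(\xi;\gamma_{i,l}\mid\gamma_{i,1},\dots,\gamma_{i,l-1}).
\end{equation}

Fix $i$, $l$, and the values of $\gamma_{i,1},\dots,\gamma_{i,l-1}$. As the $w_j$ commute,
\[
z:=(\gamma_{i,1}\cdots\gamma_{i,l-1})^{-1}c_i^{-1}x=\gamma_{i,l}\,z',
\]
where $z'$ is independent of $\gamma_{i,l}$ and has law $c_i^{-1}\mu$. The set $\xi$ determines $z$ up to
an error $\delta$. So, by \eqref{eq:gap}, there is $\gamma\in S$ such that the conditional laws of $\xi$
given $\gamma_{i,l}=\gamma$ and given $\gamma_{i,l}=1$ differ by at least $\delta/\diam Y$ in total
variation. By Pinsker's inequality, each term of the sum in \eqref{eq:info} is at least
$c:=\delta^2/(2|S|(\diam Y)^2)$. Letting $L\to\infty$ we get $cP\le\dim Y\log\La$, which is false for
large $P$.
\end{proof}

\begin{proposition}\label{prop:flat}
If $G$ acts smoothly on a manifold $X$, then there is a point of $X$ at which all elements of
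$D_\infty=G_\R'$ are flat.
\end{proposition}

\begin{proof}
Let $n=\dim X$, and let $Y$ be the bundle of complete flags in $TX$. By Proposition~\ref{prop:inv},
$G_\R$ preserves a probability measure $\tilde\mu$ on $Y$. Let $\mu$ be its projection to $X$.

We use a configuration known from the groups of Brin \cite{Brin} and Navas \cite{Navas}. Let
$J:=(0,1)$. Choose $1\ne v_1\in G_J$, an open interval $U\subseteq J$ whose images $v_1^iU$, $i\in\Z$, are
disjoint, and $v_0\in G_\R$ with $v_0J\subseteq U$. For an integer $Q\ge1$, to be fixed later, a
\emph{word of length $L$} is a product of $L$ of the letters $v_1^iv_0$, $|i|\le Q$. There are $(2Q+1)^L$
such words $w$, and the intervals $wJ$ are pairwise disjoint. We write $\E$ for the average over them.
Set
\[
\ell(g,x):=\max\{\|Dg(x)\|,\|Dg(x)^{-1}\|\}\ge1,\qquad \lambda:=\max_{x\in X}\log\ell(v_0,x).
\]
Note that $\lambda$ does not depend on $Q$.

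\smallskip\noindent\emph{Step 1: For each $Q$ there is $L_0$ such that the words of length $L_0$ satisfy}
\begin{equation}\label{eq:exp}
\E\int\log\big(2\ell(w,x)\big)\,d\mu(x)\le(\lambda+1)L_0.
\end{equation}
For a flag $F=(F_j)\in Y$ let $\alpha_j(g,F)$ be the logarithm of the norm of the map induced by $Dg$ on
$F_j/F_{j-1}$. This is a continuous additive cocycle, and $|\alpha_j(v_0,\cdot)|\le\lambda$. If
$E\subseteq Y$ is invariant under all letters, hence under $v_0$ and $v_1$, then
$g\mapsto\int_E\alpha_j(g,\cdot)\,d\tilde\mu$ is a homomorphism on $\langle v_0,v_1\rangle$. Its average
over the letters equals its value at $v_0$, which has modulus at most $\lambda\tilde\mu(E)$.

By Kakutani's random ergodic theorem \cite{Kakutani}, the invariant sets of the skew product driven by
independent letters come from such sets $E$. Hence $L^{-1}\alpha_j(w,F)$ converges in $L^1$, as the length
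$L$ of the random word tends to infinity, to a function bounded by $\lambda$. So there is a length $L_1$
for which
\[
\log2+\E\int\max_j|\alpha_j(w,F)|\,d\tilde\mu(F)\le(\lambda+\tfrac12)L_1.
\]
In orthonormal frames adapted to $F$ and $wF$, the matrix of $Dw$ is triangular with diagonal entries
$\pm e^{\alpha_j(w,F)}$. Change the metric on the pullback of $TX$ to $Y$ by multiplying lengths in
$F_j\cap F_{j-1}^\perp$ by $K^j$. For large $K$ the off-diagonal entries become so small that, for the
finitely many words of length $L_1$, the new norms of $Dw$ and of its inverse are at most
$2\exp\max_j|\alpha_j(w,F)|$. The two metrics are equivalent and $\tilde\mu$ is invariant. So for words of
length $kL_1$ the left side of \eqref{eq:exp} is at most $C+(\lambda+\frac12)kL_1$. Take $k$ large.

\smallskip\noindent\emph{Step 2: Any $a,b\in G_J$ commute on $\supp\mu$.}
Otherwise there is $\ep>0$ such that $Z:=\{y:|aby-bay|\ge\ep\}$ has measure at least $\ep$. Fix $Q$ with
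\begin{equation}\label{eq:Q}
\log(2Q+1)>72n(\lambda+1)/\ep.
\end{equation}
Let $L$ be a large multiple of $L_0$, and put $\La:=\exp(8(\lambda+1)L/\ep)$. The constants below do not
depend on $L$.

Cut a word $w$ of length $L$ into blocks of length $L_0$. Call $(w,y)$ \emph{regular} if the product of the
numbers $2\ell$, taken over the blocks at the successive images of $y$, is at most $\La$. By
\eqref{eq:exp} and Markov's inequality, this fails with probability at most $\ep/8$. There are only
finitely many blocks, and their derivatives are uniformly continuous. So, by induction over the blocks,
there is $\delta_0>0$ such that for regular $(w,y)$
\begin{equation}\label{eq:lip}
\begin{aligned}
|wy-wy'|&\le\La|y-y'|&&\text{if }|y-y'|\le\delta_0/\La,\\
|y-y'|&\le\La|wy-wy'|&&\text{if }|wy-wy'|\le\delta_0/\La.
\end{aligned}
\end{equation}
Call $(w,y)$ \emph{good} if $y\in Z$ and $(w,ay)$, $(w,by)$, $(w,aby)$, $(w,bay)$ are regular. This has
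probability at least $\ep/2$. Since $\mu$ is invariant, there is $x\in X$ such that $(w,w^{-1}x)$ is good
for at least $\frac\ep2(2Q+1)^L$ words $w$.

Write $a_w:=waw^{-1}$ and $b_w:=wbw^{-1}$, and let $\delta:=c\La^{-3}$ with a small constant $c$. The space
$X^3$ is covered by $O(\La^{9n})$ sets of diameter $\delta$. By \eqref{eq:Q}, for large $L$ there are two
of our words $w\ne w'$ for which the triples $(a_wx,b_wx,b_wa_wx)$ and
$(a_{w'}x,b_{w'}x,b_{w'}a_{w'}x)$ are $\delta$-close. By \eqref{eq:lip},
\[
|a_wb_wx-a_wb_{w'}x|\le C\La^2\delta,\qquad |b_{w'}a_wx-b_{w'}a_{w'}x|\le C\La^2\delta,
\]
where $C\ge1$ is a Lipschitz constant for $a$ and $b$. But $a_w$ and $b_{w'}$ commute, because
$wJ\cap w'J=\emptyset$. Hence $|a_wb_wx-b_wa_wx|\le3C\La^2\delta$. For $y=w^{-1}x$ another application of
\eqref{eq:lip} gives $|aby-bay|\le3Cc$. For small $c$ this contradicts $y\in Z$.

\smallskip\noindent\emph{Step 3: Conclusion.}
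Since $G_J$ is not abelian, the action of $G_\R$ on $\supp\mu$ has a nontrivial kernel. By
Lemma~\ref{lem:simple}(2), $D_\infty$ fixes every $x\in\supp\mu$. So it acts linearly on the finite
dimensional space of $k$-jets of functions at $x$, either trivially or faithfully. Take non-commuting
$a,b\in D_\infty$, and conjugate them by translations to pairs $a_i,b_i$, $i\in\N$, such that different
pairs have disjoint supports. In a faithful representation the matrices $a_i$ would be linearly
independent, since $b_j$ commutes with $a_i$ exactly if $i\ne j$. So the representation is trivial for
every $k$.
\end{proof}

\subsection{The sets $X_q$}\label{ssec:Xq}
For a smooth action of $G$ on $X$ and $q\in S^1$ we set
\[
X_q:=\{x\in X:\text{all elements of $D_q$ are flat at }x\}.
\]
Then $gX_q=X_{gq}$, and
\begin{equation}\label{eq:jets}
g\equiv_qg'\quad\Rightarrow\quad g\text{ and $g'$ have the same infinite jet at each }x\in X_q.
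\end{equation}
The set $\{(q,x):x\in X_q\}$ is compact, because an element of $D_q$ belongs to $D_{q'}$ for all $q'$
near $q$.

Suppose that $\Ga$ acts smoothly and nontrivially on a connected manifold $X^0$. Then $G$ acts on the
\emph{induced manifold} $X:=G\times_\Ga X^0$. It consists of finitely many copies of $X^0$, which are
permuted transitively by $G$. The group $\Ga$ acts nontrivially on each of them, and on one of them,
which we identify with $X^0$, it acts in the given way.

\begin{corollary}\label{cor:Xq}
In an induced manifold the sets $X_q$, $q\in S^1$, are pairwise disjoint, and each of them meets $X^0$.
\end{corollary}

\begin{proof}
The set of $q$ with $X_q\cap X^0\ne\emptyset$ is closed and $\Ga$-invariant. It is nonempty, by
Proposition~\ref{prop:flat} and transitivity on the components. So it is $S^1$.
If $x\in X_q\cap X_{q'}$ with $q\ne q'$, then $\theta$ is flat at $x$, by Lemma~\ref{lem:simple}(3). Being an
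involution, $\theta$ preserves a Riemannian metric, and hence is trivial on the component of $x$.
This is impossible, since $\Ga$ is simple and acts nontrivially there.
\end{proof}

\section{The action of small translations}\label{sec:trans}

\subsection{Word length}
Let $|g|$ denote the word length in $G$. Binary expansion shows that
\begin{equation}\label{eq:len}
|t_\tau|\le C_R(j+1)\quad\text{for }\tau\in2^{-j}\Z\cap[-R,R].
\end{equation}
Let $G$ act smoothly on $X$, and regard $g\in G$ as a map from $X$ to the ambient Euclidean space. For a
generator $\gamma$, Fa\`a di Bruno's formula gives
$\|\gamma g\|_{C^k}\le C\|g\|_{C^k}+C(1+\|g\|_{C^{k-1}})^k$. So, by induction on $k$,
\begin{equation}\label{eq:Ck}
\|g\|_{C^k}\le C_k^{|g|+1}.
\end{equation}

Since $|T_j|=O(j)$, these estimates give only exponential bounds for $T_j$. Along the sets $X_q$ much more
is true.

\begin{proposition}\label{prop:small}
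The following holds for large $j$, uniformly for $|q|\le1$.
\begin{enumerate}[$(1)$]
\item There is $g\in G$ with $|g|\le C\log j$ and $g\equiv_yT_j$ for all $y$ with $|y-q|\le j^{-C}$.
\item For each smooth action of $G$ on a manifold $X$ and each $k$,
\[
|T_jx-x|+|DT_j(x)v-v|=O(j^{-k}),
\]
uniformly for $x\in X_q$ and tangent vectors $v$ at $x$ with $|v|\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a set $\cT$ of pairs $(l,j)$ with $j\ge j_l$ \emph{controlled} if, for each $R$, the following holds
uniformly for $|q|\le R$ and for $(l,j)\in\cT$ with $l$ large:
\begin{enumerate}[(a)]
\item There is $g\in G$ with $|g|\le Cl$ and $g\equiv_yT_j$ for $|y-q|\le2^{-Cl}$.
\item For each smooth action and each $k$, we have $|T_jx-x|=O(2^{-kl})$ for $x\in X_q$.
\end{enumerate}
It suffices to check (a) and (b) for $q$ in one subinterval of $[-2,2]$ of length at least $2^{-Cl}$, which
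may depend on $(l,j)$. Indeed, by \eqref{eq:len} any other $q$ is moved into this interval by a
translation of word length $O(l)$. This translation commutes with $T_j$, and it is bi-Lipschitz on $X$
with constant $2^{O(l)}$.

\smallskip\noindent\emph{Step 1: The set of pairs $(l,j_l)$ is controlled.}
For $|q-p_{l,0,1}|\le\frac14s_l$ we may take $g=u$ in (a), by Lemma~\ref{lem:rel}(2).

For (b) let $|q-p_l|\le\frac12s_l$, $x\in X_q$, and $n=\dim X$. Among the $2^l$ points
\[
x_w:=t_{8ws_l}x\in X_{q+8ws_l},\qquad 0\le w<2^l,
\]
there are two with $w\ne w'$ and $|x_w-x_{w'}|\le C2^{-l/n}$. We may assume that $w_\beta=1$ and
$w'_\beta=0$ for some $\beta$. Consider $\tilde u:=t_{-\beta d_l}\,u\,t_{\beta d_l}$. Since $d_l$ is a power
of $2$ of size comparable to $l^{-3}$, we have $|\tilde u|=O(\log l)$. By Lemma~\ref{lem:rel}(2) and
\eqref{eq:jets}, $\tilde u$ is flat at $x_{w'}$, while $\tilde ux_w=T_{j_l}x_w$. Taylor's formula and
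\eqref{eq:Ck} give, for every $k$,
\[
|T_{j_l}x_w-x_w|\le l^{C_k}\,2^{-kl/n}.
\]
Translating back, we find $|T_{j_l}x-x|\le2^{Cl}\,l^{C_k}\,2^{-kl/n}$, where $C$ does not depend on $k$.
This proves (b).

\smallskip\noindent\emph{Step 2: If $\cT$ is controlled, then so is}
\[
\{(l,j+i^\kappa):(l,j)\in\cT,\ 0\le i\le j_{l+1}\}.
\]
For the finitely many $i<i_0$ use $T_{j+i^\kappa}=\De^{-i^\kappa}T_j\De^{i^\kappa}$. Let $i\ge i_0$. Then
$r_i\ge2^{-Cl}$, and so $2^{-j}\le2^{-j_l}\le r_i/100$ for large $l$. By Lemma~\ref{lem:rel}(1),
\[
T_{j+i^\kappa}\equiv_yf_2T_jf_2^{-1}T_j^{-1}\quad\text{for }|y-p_i|\le\tfrac34r_i.
\]
Let $|q-p_i|\le\frac12r_i$. Let $g_1$ and $g_2$ be the elements provided by (a) for $T_j$ at the points
$T_j^{-1}q$ and $f_2^{-1}T_j^{-1}q$. Then $f_2g_2f_2^{-1}g_1^{-1}$ satisfies (a) for $T_{j+i^\kappa}$ at $q$,
with a larger constant. For $x\in X_q$ put $x_1:=T_j^{-1}x$ and $x_2:=f_2^{-1}x_1$. Then
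\[
|T_{j+i^\kappa}x-x|\le|f_2T_jx_2-f_2x_2|+|x_1-T_jx_1|,
\]
which gives (b).

\smallskip\noindent\emph{Step 3: Conclusion.}
By Hilbert's solution of Waring's problem \cite{Hilbert}, every nonnegative integer is a sum of a
fixed number, depending only on $\kappa$, of $\kappa$th powers of nonnegative integers. Applying Step~2 that many times,
we see that $\{(l,j):j_l\le j<j_{l+1}\}$ is controlled. On this set $l$ is comparable to $\log j$. This
proves (1) and the estimate for $|T_jx-x|$.

For the derivative, consider the manifold $\hat X$ of rays in $TX\oplus\R$, on which $g$ acts by
$Dg\oplus1$. It contains $TX$ as an invariant open subset. If $g$ is flat at $x$, then it is flat at all
points of $\hat X$ above $x$. So $\hat X_q$ contains all tangent vectors at points of $X_q$. Since the unit
ball bundle is compact, the estimate just proved, applied to $\hat X$, completes (2).
\end{proof}

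\begin{theorem}\label{thm:lip}
Let $X$ be an induced manifold as in \ref{ssec:Xq}. There are $C$ and $j_*$ such that
\[
C^{-1}2^{-j}\le|T_jx-x|\le C\,2^{-j}\qquad\text{for }j\ge j_*,\ |q|\le1,\ x\in X_q.
\]
\end{theorem}

\begin{proof}
Let $j$ be large, let $g$ be as in Proposition~\ref{prop:small}(1), and put $\Phi:=g-\id$, a map from $X$ to
the ambient space. By \eqref{eq:jets}, $g$ has the same jet as $T_j$ both at $x$ and at
$x':=T_jx\in X_{q+2^{-j}}$. Since $T_j^2=T_{j-1}$,
\[
\Phi(x)=x'-x,\qquad \Phi(x)+\Phi(x')=T_{j-1}x-x.
\]
We have $\|\Phi\|_{C^2}\le j^C$ by \eqref{eq:Ck}. By Proposition~\ref{prop:small}(2), $\|D\Phi(x)\|$ and
$|x'-x|$ decay faster than any power of $j$. So there is $j_*\ge1$ such that, for $j>j_*$,
\[
|\Phi(x')-\Phi(x)|\le C\big(\|D\Phi(x)\|+j^C|x'-x|\big)|x'-x|\le j^{-2}|x'-x|,
\]
and consequently
\[
(2-j^{-2})\,|T_jx-x|\le|T_{j-1}x-x|\le(2+j^{-2})\,|T_jx-x|.
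\]
As $\sum j^{-2}<\infty$, the quantity $2^j|T_jx-x|$ is comparable to $|T_{j_*}x-x|$, uniformly in $j$ and
$x$. The latter is a continuous function on the compact set $\bigcup_{|q|\le1}X_q$, and it does not
vanish, by Corollary~\ref{cor:Xq}.
\end{proof}

\section{Critical regularity of \texorpdfstring{$\Ga_M$}{Gamma}}\label{sec:crit}

Recall that $g_*=[\De,f_4]\in\Ga_M$.

\begin{theorem}\label{thm:lower}
Let $\Ga_M$ act smoothly and nontrivially on a closed manifold, and fix any smooth atlas. Then there are
finitely many charts $\psi$ of this atlas, compact sets $K_\psi$, and $c>0$ such that
\[
\max_\psi\ \sup_{K_\psi}\big\|(\psi\circ g_*\circ\psi^{-1})^{(p)}\big\|\ \ge\ c^p\,p!\,M_p
\qquad\text{for all large }p.
\]
\end{theorem}

\begin{proof}
Being infinite and simple, $\Ga_M$ preserves each component. Let $X^0$ be one on which it acts
nontrivially, and let $X$ be the induced manifold. Choose finitely many charts $\psi:V\to\R^n$ and closed
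balls $K_\psi\subseteq\psi(V\cap g_*^{-1}V)$ such that the interiors of the sets $\psi^{-1}(K_\psi)$ cover
the fixed point set of $g_*$ in $X^0$; a chart may be used repeatedly. Denote the left side of the asserted
inequality by $p!\,S_p$.

Let $k$ be large. By Corollary~\ref{cor:Xq} there is $x\in X_{q_k}\cap X^0$. Put
$x':=t_{8\vr_k}x\in X^0$. By Lemma~\ref{lem:rel}(3) and \eqref{eq:jets}, $g_*$ is flat at $x'$, and
$g_*x=t_{\ep_k}x$. Both $8\vr_k$ and $\ep_k$ are powers of $2$. So Theorem~\ref{thm:lip} gives
\[
|x-x'|\le C\vr_k,\qquad |g_*x-x|\ge C^{-1}\ep_k\ge c\,h_M(c_0\vr_k).
\]
For large $k$ the points $x$ and $x'$ lie in a common set $\psi^{-1}(K_\psi)$. Taylor's formula at
$\psi(x')$ then yields
\[
h_M(c_0\vr_k)\le C\,(C\vr_k)^p\,S_p\qquad\text{for all }p\ge2,
\]
with $C$ independent of $k$ and $p$. Given a large $p$, choose $k$ with
$c_0\vr_k/32<1/m_p\le c_0\vr_k$. By \eqref{eq:hM},
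\[
M_p\,m_p^{-p}=h_M(1/m_p)\le h_M(c_0\vr_k)\le C\,(32C/c_0)^p\,m_p^{-p}\,S_p,
\]
which is the assertion.
\end{proof}

\begin{theorem}\label{thm:main}
Let $M$ be log-convex and strongly non-quasianalytic. Then $\Ga_M$ is a finitely generated infinite simple
group of $\cE^{\{M\}}$-diffeomorphisms of $S^1$. For every ultradifferentiable class $\cF$ the following
are equivalent:
\begin{enumerate}[$(1)$]
\item $\Ga_M$ has a faithful action of class $\cF$ on $S^1$.
\item $\Ga_M$ has a nontrivial action of class $\cF$ on some closed manifold.
\item $\cE^{\{M\}}\subseteq\cF$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first statement follows from \ref{ssec:M}, \ref{ssec:gen}, and Lemma~\ref{lem:simple}. It implies
$(3)\Rightarrow(1)$, and $(1)\Rightarrow(2)$ is trivial.

$(2)\Rightarrow(3)$ Apply Theorem~\ref{thm:lower} in an atlas in which the action is of class $\cF$. If
$\cF=\cE^{\{\fN\}}$, we obtain $\lambda$, $\rho$, and $C$ with $M_p\le C\rho^pN^\lambda_p$ for all $p$, since only
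finitely many compact sets are involved. If $\cF=\cE^{(\fN)}$, we obtain such a constant $C$ for every
$\lambda$ and every $\rho>0$. In either case (3) follows from the definitions.
\end{proof}

\begin{corollary}\label{cor:Gevrey}
Let $s>1$. There are finitely generated simple groups $\Ga_1$ and $\Ga_2$ such that, for $s'\ge1$:
\begin{enumerate}[$(1)$]
\item $\Ga_1$ has a nontrivial action of Gevrey order $s'$ on some closed manifold if and only if $s'\ge s$.
\item $\Ga_2$ has a nontrivial action of Gevrey order $s'$ on some closed manifold if and only if $s'>s$.
\end{enumerate}
Whenever such an action exists, there is one on the circle. Moreover, $\Ga_1$ has no nontrivial action in
the Gevrey class of order $s$ of Beurling type.
\end{corollary}

\begin{proof}
The sequences with $m_k=k^{s-1}$ and $m_k=k^{s-1}\log(e+k)$ satisfy the assumptions of \ref{ssec:M}.
Apply Theorem~\ref{thm:main} and the inequalities in its proof.
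\end{proof}

\begin{corollary}\label{cor:smooth}
For each ultradifferentiable class $\cF$ there is a finitely generated infinite simple group of smooth
diffeomorphisms of $S^1$ which has no nontrivial action of class $\cF$ on any closed manifold.
\end{corollary}

\begin{proof}
The index set of $\fN$ has a countable cofinal subset. So a diagonal argument gives a single sequence $N$
with $\cF\subseteq\cE^{\{N\}}$. Choose $M$ inductively with $m_{k+1}\ge2m_k$ and $M_k\ge k!\,N_k$ for $k\ge1$.
Then $M$ satisfies the assumptions of \ref{ssec:M}, and Theorem~\ref{thm:lower} excludes nontrivial actions
of $\Ga_M$ of class $\cE^{\{N\}}$.
\end{proof}

\end{document}
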